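\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\bN}{\mathbf N}
\newcommand{\cP}{\mathcal P}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{[\![\,#1\,]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Conformal blow up on minimal submanifolds]{Conformal blow up on minimal submanifolds for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing quintic and cubic Schr\"odinger equations on a closed Riemannian manifold, without any symmetry. A closed connected hypersurface (quintic case) or submanifold of codimension two (cubic case) is the blow up set of a solution with the conformal speed $1/(T-t)$ if and only if it is minimal. On a surface, the curves which occur are thus the simple closed geodesics. Neither nondegeneracy nor analyticity is required. The transverse instability of the profile is overcome by a Carleman estimate.
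\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n$. This paper deals with the equation
\begin{equation}\label{nls}
i\pa_tu+\Delta u=-|u|^{p-1}u,\qquad p=1+\frac4k,\quad k\in\{1,2\},\quad n>k .
\end{equation}
The nonlinearity is quintic or cubic. It is $L^2$-critical in dimension $k$, hence supercritical on $M$. The equation is invariant under phase rotation, time translation and $u(t)\mapsto\bar u(-t)$. The mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}
\]
are conserved. Solutions are always taken in $C([0,T),H^m(M))$ with $m>n/2+2$ and $T<\infty$. The \emph{blow up set} $\mathcal S(u)$ consists of the points having no neighborhood on which $\int(|\nabla u|^2+|u|^{p+1})$ stays bounded as $t\to T$. We want to know how this set, the blow up speed and the metric constrain each other.

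\medskip

For the critical equation on $\R^k$ there are two classical regimes. The log log regime, with $\|\nabla u\|_{L^2}^2\sim\log|\log(T-t)|/(T-t)$, is due to Perelman \cite{Pe} and Merle and Rapha\"el \cite{MR}. In the conformal regime $\|\nabla u\|_{L^2}\sim1/(T-t)$, see \cite{BW}. Rapha\"el \cite{Ra} discovered that the first one produces supercritical solutions blowing up on a circle. This was extended to spheres in \cite{RS1}, to circles in $\R^3$ in \cite{HR,Zw}, and to several concentric spheres, for a double power nonlinearity, in \cite{Zh}. The conformal regime has no such extension. Indeed, by an observation of Merle (see \cite{MRS}), the virial identity forces every supercritical solution of finite variance on $\R^n$ to satisfy
\begin{equation}\label{merle}
\int_0^T(T-t)\|\nabla u(t)\|_{L^2}^2\,dt<\infty .
\end{equation}
Blow up criteria without symmetry or finite variance have been obtained recently \cite{LY}, but they do not describe the singularity. Arbitrary compact blow up sets are known for a nonconservative variant of the equation \cite{CMZ}.

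\medskip

On domains and manifolds, conformal blow up at a point for the critical equation is constructed in \cite{BGT,BCD}; see \cite{RS2} for inhomogeneous nonlinearities. Our starting point is the work of Godet \cite{Go}, who proved that the quintic equation on a rotationally symmetric surface has radial solutions blowing up on a parallel with the log log speed. He asked for other surfaces with blow up on a curve, and noted that compactness seemed to obstruct the conformal regime in curved geometries. In all the published constructions that we know for \eqref{nls}, a blow up set of positive dimension comes from a symmetry or a product structure, and the solution is constant along it.

\medskip

We remove the symmetry and determine exactly which submanifolds of codimension $k$ carry the conformal regime. Here is a short form of the result; see Section \ref{s:statement} for more.

\begin{thm}\label{t:main}
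Let $\Sigma\subset M$ be a smooth closed connected embedded submanifold of codimension $k$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Sigma$ is minimal.
\item[(ii)] There is a solution of \eqref{nls} with $\mathcal S(u)=\Sigma$ such that $(T-t)\|\nabla u(t)\|_{L^2}$ has a finite positive limit.
\item[(iii)] There is a solution with $\mathcal S(u)\subset\Sigma$ for which \eqref{merle} fails.
\end{enumerate}
\end{thm}

\begin{rem}
Every closed surface has a simple closed geodesic, and every closed manifold of dimension $3\le n\le7$ has a smooth closed embedded minimal hypersurface \cite{Pi,SS}. So the quintic equation blows up on a hypersurface on \emph{every} closed manifold of dimension $2\le n\le7$, and the Euclidean bound \eqref{merle} is false on each of them.
\end{rem}

\begin{rem}
On the round $S^2$ the admissible curves are the great circles, whereas the parallels of \cite{Go} need not be geodesics. On a closed hyperbolic surface there are infinitely many. On the cubic torus $\mathbb T^3$, the energy critical equation has solutions blowing up on the Schwarz P surface. On any closed three-manifold, the cubic equation blows up on each simple closed geodesic.
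\end{rem}

\begin{rem}
Concentration on geodesics and minimal submanifolds is well known for singularly perturbed elliptic equations \cite{DKW,MM,MSY}. We borrow from these works the expansion to all orders in Fermi coordinates. They require a nondegenerate submanifold and exclude resonant values of the concentration scale. Here the scale runs through all small values, and no nondegeneracy is assumed.
\end{rem}

\begin{rem}
We make no claim of stability or uniqueness. The restriction $k\le2$ ensures that the nonlinearity is smooth.
\end{rem}

\section{Preliminaries}

\subsection{Geometrical setting}
Let $\Sigma$ be as in Theorem \ref{t:main} and $r=\mathrm{dist}(\cdot,\Sigma)$. The exponential map identifies a tube around $\Sigma$ with a set of points $(\sigma,x)$ of the normal bundle $N\Sigma$, and then $r=|x|$. This bundle need not be trivial. Functions on $\Sigma$ are regarded as functions of $(\sigma,x)$.

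Let $\nabla_H$ be the horizontal gradient given by the normal connection, and $\Delta_H=-\nabla_H^*\nabla_H$ in $L^2(dx\,d\sigma)$. The operator $\nabla_H$ commutes with integration over the fibers and with $O(k)$-invariant operators on the fibers. If $q$ is radial, $\alpha$ is a function on $\Sigma$ and $a$ is a section of $N\Sigma$, then
\[
\Delta_H(\alpha q)=(\Delta_\Sigma\alpha)q,\qquad \Delta_H(a\cdot\nabla q)=(\Delta^\perp a)\cdot\nabla q ,
\]
where $\Delta^\perp\le0$ is the connection Laplacian.

Write the Riemannian measure as $J\,dx\,d\sigma$ and let $\mathbf H$ be the mean curvature vector. The expansion of Jacobi fields along normal geodesics \cite{Gr} gives
\begin{equation}\label{fermi}
\begin{gathered}
|\nabla f|^2=|\nabla_xf|^2+(1+O(r))|\nabla_Hf|^2+O(r^2)|\nabla f|^2,\\
J=1-\mathbf H\cdot x+O(r^2).
\end{gathered}
\end{equation}
The remainders in the first line are quadratic forms with smooth coefficients. Since $\nabla(r^2/2)=x\cdot\nabla_x$, the Hessian of $r^2/2$ is half the Lie derivative of $g$ along the dilations. Hence
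\begin{equation}\label{hess}
\begin{gathered}
\big(g-\nabla^2\tfrac{r^2}2\big)(\nabla f,\nabla f)=(1+O(r))|\nabla_Hf|^2+O(r^2)|\nabla f|^2,\\
\Delta\tfrac{r^2}2=k+x\cdot\nabla_x\log J .
\end{gathered}
\end{equation}

For $\la>0$ we set $y=x/\la$ and
\[
(\I W)(\sigma,x)=\la^{-k/2}J^{-1/2}W(\sigma,y).
\]
We denote by $\ip\cdot\cdot$ the real $L^2$ product, on $M$ or on $N\Sigma$, and by $\|\cdot\|$ its norm. The real product over the fibers is denoted by $(\cdot,\cdot)$ and is a function on $\Sigma$. It is taken with $J\,dx$ in the tube and with $dy$ on $N\Sigma$, so that $\I$ preserves it.

By \eqref{fermi}, $\I^{-1}\la^2\Delta\I=\Delta_y+\la^2\mathcal B$. The Taylor coefficients of $\mathcal B$ in $\la$ are real symmetric differential operators, with coefficients polynomial in $y$. The first one is
\[
\Delta_H+B,\qquad B=\dv_y\big(b_2(\sigma,y)\nabla_y\big)+b_0(\sigma),
\]
where $b_2$ is a symmetric matrix of quadratic forms in $y$. \emph{If $\Sigma$ is minimal}, then also
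\begin{equation}\label{kappa}
J^{-2/k}=1+\la^2\kappa ,
\end{equation}
where the Taylor coefficients of $\kappa$ are polynomials in $y$ and the first one, $\kappa_0$, is a quadratic form.

\subsection{Ground state and spectral property}
Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^p=0$ on $\R^k$. It satisfies $\|\nabla Q\|_{L^2}^2=\frac k2\|Q\|_{L^2}^2$ and $Q\gtrsim\langle y\rangle^{-1/2}e^{-|y|}$. Set
\[
\Lambda=\tfrac k2+y\cdot\nabla,\qquad L_+^0=-\Delta+1-pQ^{p-1},\qquad L_-^0=-\Delta+1-Q^{p-1}.
\]
We use the following classical facts \cite{We,Kw}. The kernel of $L^0_+$ is spanned by the $\pa_jQ$. The kernel of $L_-^0$ is $\R Q$, and $L_-^0$ is coercive in $H^1$ on $Q^\perp$. Moreover
\begin{equation}\label{alg}
L_+^0\Lambda Q=-2Q,\quad L_-^0(yQ)=-2\nabla Q,\quad (Q,\Lambda Q)=0,\quad (|y|^2Q,\Lambda Q)<0 .
\end{equation}

Let $\mathcal Y$ be the space of smooth functions on $N\Sigma$ each of whose derivatives is $O(\langle y\rangle^Ce^{-|y|})$ for some $C$. It contains $Q$. If $F\in\mathcal Y$ is orthogonal to $\ker L^0_\pm$ on every fiber, then $L_\pm^0f=F$ has a solution in $\mathcal Y$. This follows by comparison with the supersolutions $|y|^Ce^{-|y|}$ for large $|y|$, and elliptic regularity.

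\section{Precise statement of the results}\label{s:statement}

\begin{thm}[\textbf{Existence}]\label{t:ex}
Let $\Sigma$ be as in Theorem \ref{t:main} and minimal. There is $c_0>0$ such that for every $c\ge c_0$ and every integer $m>n/2+2$, equation \eqref{nls} has a solution $u\in C([0,T),H^m(M))$ with the following properties.

\noindent 1) Decomposition: with $\ell(t)=c(T-t)$ and some real function $\Gamma$,
\[
u(t)=\frac{e^{i\Gamma(t)}}{\ell^{k/2}}\,Q\Big(\frac r\ell\Big)+\tilde u(t),\qquad \|\tilde u\|_{L^2}+\ell\|\nabla\tilde u\|_{L^2}=O(T-t).
\]
2) Blow up on $\Sigma$: we have $\mathcal S(u)=\Sigma$. As $t\to T$, $u(t)\to0$ in $H^m_{\rm loc}(M\setminus\Sigma)$ and $|u(t)|^2\rightharpoonup\|Q\|_{L^2}^2\,d\sigma$ as measures.

\noindent 3) Conformal speed: $(T-t)\|\nabla u(t)\|_{L^2}\to c^{-1}\mathrm{Vol}(\Sigma)^{1/2}\|\nabla Q\|_{L^2}$.
\end{thm}

The converse makes no assumption on the mass or on the shape of the solution.

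\begin{thm}[\textbf{Necessity}]\label{t:nec}
Let $u$ be a solution of \eqref{nls}.

\noindent a) Let $\Sigma$ be as in Theorem \ref{t:main}. If $\mathcal S(u)\subset\Sigma$ and \eqref{merle} fails, then $\Sigma$ is minimal and $\mathcal S(u)=\Sigma$.

\noindent b) Assume that $\mathcal H^{n-k+1}(\mathcal S(u))=0$ and
\[
\limsup_{t\to T}\ (T-t)\int_t^{(t+T)/2}\|\nabla u\|_{L^2}^2>0 .
\]
Then $\mathcal S(u)$ contains the support of a nonzero stationary $(n-k)$-varifold.
\end{thm}

Theorem \ref{t:main} follows from Theorems \ref{t:ex} and \ref{t:nec} a).

\medskip

\textbf{Sketch of the proof.} We first build an approximate solution of width $\la\sim T-t$ with an error $O(\la^\infty)$. One would usually correct it by integrating backward from the singularity, as in \cite{BW,RS2}. This is not available here. A flat soliton sheet is unstable under tangential modulations \cite{ZR,RT}, and frequencies of order $1/\la$ are expected to be amplified by a factor $e^{C/\la}$, in both directions of time.

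We prove instead a Carleman estimate for the linearized operator, with a power of $\la$ as weight. By the usual duality argument it yields a right inverse which loses only a fixed power of $\la$. The linearized energy has an unbounded number of negative directions, but we never separate them. They cancel in a suitable combination of the energy identity and a virial type identity, and a sharp Hardy inequality in time shows that what is left is positive. This last step requires the variation of the mass per fiber to be negligible, which comes from the critical identity $(Q,\Lambda Q)=0$.

Section \ref{s:profile} constructs the approximate solution and Section \ref{s:lin} studies the linearized equation. The Carleman estimate is proved in Section \ref{s:carl}. Section \ref{s:concl} completes the proof of Theorem \ref{t:ex} and proves Theorem \ref{t:nec}. Until that last proof, $\Sigma$ is minimal.

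\section{Construction of the profile}\label{s:profile}

We reverse time, so that blow up occurs as $t\to0^+$. Let $\omega$ be a smooth real function with $\omega(0)=1$. Define $\la(t)\sim t$ and $\Gamma(t)$ by
\[
\la_t=\omega(\la),\qquad\la(0)=0,\qquad\Gamma_t=\la^{-2}.
\]
We use $\la$ as the time variable. Since $|\nabla r|=1$, by \eqref{hess} and \eqref{kappa} the function $e^{i\Gamma+i\omega r^2/4\la}\,\I W$ solves \eqref{nls} in the tube if and only if
\begin{multline}\label{eqW}
i\omega\la^2\pa_\la W+\Delta_yW-W+|W|^{p-1}W\\
+\la^2\Big(\mathcal B-\tfrac14\la\omega\omega'|y|^2+\kappa|W|^{p-1}\Big)W=0 .
\end{multline}

Define an endomorphism $\mathcal E$ of $N\Sigma$ by
\[
\tfrac12\|Q\|_{L^2}^2\,\mathcal Ea=\big([B,a\cdot\nabla]Q-(a\cdot\nabla\kappa_0)Q^p,\nabla Q\big).
\]
It is linear in $(b_2,\kappa_0)$, so it is divided by $c^2$ when $g$ is replaced by $c^2g$. If $u$ is a solution of width $t$ for $c^2g$, then $c^{k/2}u(c^2t)$ is a solution of width $ct$ for $g$. It therefore suffices to prove Theorem \ref{t:ex} with $c=1$ under the assumption
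\begin{equation}\label{small}
\sup_\Sigma|\mathcal E|<1 .
\end{equation}

\begin{pro}[\textbf{Formal solution}]\label{p:formal}
Equation \eqref{eqW} has a formal power series solution $\omega=1+\sum_{j\ge1}\omega_j\la^j$, $W=e^{i\gamma}\Phi(\la,\sigma,y+a)$, with
\[
\gamma=\sum_{j\ge1}\gamma_j\la^j,\qquad a=\sum_{j\ge1}a_j\la^j,\qquad\Phi=Q+\sum_{j\ge2}\Phi_j\la^j .
\]
Here $\omega_j\in\R$, $\gamma_j\in C^\infty(\Sigma,\R)$, $a_j$ is a smooth section of $N\Sigma$, $\Phi_j\in\mathcal Y$, and $\im\Phi_2=-\frac12(a_1\cdot y)Q$.
\end{pro}

\begin{proof}
Conjugate \eqref{eqW} by the unitary formal operator $e^{i\gamma+a\cdot\nabla_y}$ and call $\mathcal G$ the resulting left hand side. This replaces $\pa_\la$ by $\pa_\la+i\gamma'+a'\cdot\nabla_y$. For any choice of the coefficients, the symmetry of $\mathcal B$ gives
\begin{equation}\label{massid}
\ip{\mathcal G}{i\Phi}=\tfrac12\omega\la^2\pa_\la\|\Phi\|^2 .
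\end{equation}
Let $\mathsf m_j$ be the coefficient of $\la^j$ in $\|\Phi\|^2$. We have $\mathcal G=O(\la^2)$ and $\mathsf m_1=0$.

Put $\mathcal L^0(f_1+if_2)=L_+^0f_1+iL_-^0f_2$, $\pi_j=(a_j,\gamma_j,\omega_j)$, $\Phi_1=0$, and for $j\ge2$ write
\begin{equation}\label{split}
\Phi_j=\tfrac{j-1}2\big(\gamma_{j-1}\Lambda Q-i(a_{j-1}\cdot y)Q\big)+\Phi_j^\flat .
\end{equation}
By \eqref{alg}, the explicit part cancels the term $(j-1)(-\gamma_{j-1}Q+ia_{j-1}\cdot\nabla Q)$ in the coefficient of $\la^j$ in $\mathcal G$. This coefficient is therefore $F_j-\mathcal L^0\Phi_j^\flat$, where $F_j\in\mathcal Y$ and $F_j-i(j-1)\Phi_{j-1}$ depends only on the $\Phi_l$ and $\pi_l$ with $l\le j-2$. At step $j$ we choose $\pi_{j-2}$ (if $j\ge3$) and $\Phi_j^\flat$ so that
\[
\mathcal L^0\Phi_j^\flat=F_j,\qquad\mathsf m_j=0 .
\]
By \eqref{alg}, this is possible provided that
\begin{equation}\label{solv}
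(F_j,\nabla Q)=0,\qquad(F_j,iQ)=0,\qquad\ip{F_j}{\Lambda Q}=\sum_{l=2}^{j-2}\ip{\Phi_l}{\Phi_{j-l}} .
\end{equation}

\textbf{Step $j=2$.} The function $F_2=BQ+\kappa_0Q^p$ is real and even, which gives the first two conditions. The symmetric operator $B$ commutes with the skew operator $\Lambda$, so $(BQ,\Lambda Q)=0$. Also
\[
(\kappa_0Q^p,\Lambda Q)=\Big(\frac k2-\frac{k+2}{p+1}\Big)\int\kappa_0Q^{p+1}dy=0 .
\]
Thus \eqref{solv} holds, and we take $\Phi_2^\flat$ real.

\textbf{Step $j=l+2\ge3$.} Using \eqref{split} for $\Phi_{l+1}$, we find
\begin{multline*}
F_j=\tfrac{l(l+1)}2\big(i\gamma_l\Lambda Q+(a_l\cdot y)Q\big)+i(\Delta_\Sigma\gamma_l)Q+(\Delta^\perp a_l)\cdot\nabla Q\\
+[B,a_l\cdot\nabla]Q-(a_l\cdot\nabla\kappa_0)Q^p-\tfrac l4\omega_l|y|^2Q+F'+F''.
\end{multline*}
Here $F'$ is known from the previous steps. The term $F''$ comes from $(\omega-1)\la^2(-\gamma'Q+ia'\cdot\nabla Q)$. It is orthogonal to $\nabla Q$, $iQ$ and $\Lambda Q$ on each fiber, so it plays no role. The conditions \eqref{solv} become
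\begin{gather*}
\big(\Delta^\perp+\mathcal E-\tfrac{l(l+1)}2\big)a_l=\text{known},\qquad\Delta_\Sigma\gamma_l=\text{known},\\
\omega_l\ip{|y|^2Q}{\Lambda Q}=\text{known once $a_l$ is chosen}.
\end{gather*}
The first equation is solvable by \eqref{small}, and the third by \eqref{alg}. As $\Sigma$ is connected, the second is solvable if $\ip{F_j}{iQ}=0$. This follows from the coefficient of $\la^j$ in \eqref{massid}, because $\mathcal G=O(\la^j)$ and $\mathsf m_1=\dots=\mathsf m_{j-1}=0$.
\end{proof}

Fix a smooth nonincreasing function $\zeta_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
\[
\zeta=\zeta_0(|y|/\log^2\la),\qquad\Omega=\{|y|\le2\log^2\la\}.
\]
We write $O_y(\la^j)$ for a function on $\Omega$ which, together with each of its derivatives in $y$, $\sigma$ and $\log\la$, is bounded by $C\la^j\langle y\rangle^C$. The notation $O(\la^\infty)$ also includes all derivatives.

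By the lower bound on $Q$, the formal solution can be written $W=Qe^\Psi$, where the coefficients of $\Psi$ and their derivatives grow at most polynomially in $y$. By Borel summation we realize $\omega$ as a smooth function, and $\Psi$ as a function on $\Omega$ with this asymptotic expansion. Then $Qe^\Psi$ solves \eqref{eqW} on $\Omega$ up to $O(\la^\infty)$, and
\begin{equation}\label{lead}
\begin{gathered}
Qe^{\re\Psi}=Q+\la a_1\cdot\nabla Q+O_y(\la^2)Q,\\
\im\Psi=\la\vartheta_0+O_y(\la^3),\qquad\vartheta_0=\gamma_1+\la\gamma_2-\tfrac12a_1\cdot x .
\end{gathered}
\end{equation}
Extend $\vartheta_0$ from a neighborhood of $\Sigma$ to a smooth function on $[0,1]\times M$.

We also truncate $r^2/2$, as in \cite{OT}. For a small $r_0>0$ let $\varphi=\int_0^rs\,\zeta_0(s/r_0)\,ds$. By \eqref{hess} and $\zeta_0'\le0$,
\begin{equation}\label{phi}
|\varphi|+|\nabla\varphi|^2\le Cr_0^2,\qquad-Cg\le\nabla^2\varphi\le(1+Cr_0^2)g .
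\end{equation}
The approximate solution is $U=Re^{i\Theta}$, where
\[
R=\I(\zeta Qe^{\re\Psi}),\qquad\Theta=\Gamma+\frac{\omega\varphi}{2\la}+\vartheta,\qquad\vartheta=\la\vartheta_0+\zeta(\im\Psi-\la\vartheta_0).
\]
Since $Q=O(\la^\infty)$ where $\zeta\ne1$,
\begin{equation}\label{err}
i\pa_tU+\Delta U+|U|^{p-1}U=O(\la^\infty)\quad\text{on }M.
\end{equation}

\section{Linearization of the equation}\label{s:lin}

In this section $\la$ is small depending on $r_0$, and the constants do not depend on $r_0$. We set $\|f\|_1^2=\|f\|^2+\la^2\|\nabla f\|^2$ and denote the dual norm by $\|\cdot\|_{-1}$. The linearized operator is
\[
\cP v=i\pa_tv+\Delta v+V_1v+V_2\bar v,\qquad V_1=\tfrac{p+1}2|U|^{p-1},\quad V_2=\tfrac{p-1}2|U|^{p-3}U^2 .
\]
Write $v=e^{i\Theta}(f_1+if_2)$ and $\la^2\cP v=ie^{i\Theta}(G_1+iG_2)$. Then
\begin{equation}\label{sys0}
\mu Df_1=L_-f_2+G_1,\qquad\mu Df_2=-L_+f_1+G_2,
\end{equation}
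where $\mu=\omega\la$ and
\begin{gather*}
D=\la\pa_\la+X+\tfrac12\dv X,\qquad X=\tfrac{2\la}\omega\nabla\Theta=\nabla\varphi+\tfrac{2\la}\omega\nabla\vartheta,\\
L_-=-\la^2\Delta+V-P,\qquad L_+=-\la^2\Delta+V-pP,\qquad P=\la^2R^{p-1}.
\end{gather*}
The potential $V=\la^2(\Theta_t+|\nabla\Theta|^2)$ equals
\[
1+\tfrac{\omega^2}4(|\nabla\varphi|^2-2\varphi)+\tfrac12\la\omega\omega'\varphi+\mu(\la\pa_\la+\nabla\varphi\cdot\nabla)\vartheta+\la^2|\nabla\vartheta|^2 .
\]
Note that $\la\pa_\la\ip fh=\ip{Df}h+\ip f{Dh}$. Equation \eqref{err} says that
\begin{equation}\label{DR}
DR=O(\la^\infty),\qquad L_-R=O(\la^\infty).
\end{equation}

By \eqref{lead}, the field $X-\nabla\varphi$ and its covariant derivative are $O_y(\la^2)$ on $\Omega$. Outside $\Omega$ this field is $O(\la^2)$ with all its derivatives. Using \eqref{hess} and $\mathbf H=0$, we get on $\Omega$
\begin{equation}\label{core}
\begin{gathered}
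V=1+O_y(\la^2),\qquad\dv X=k+O_y(\la^2),\\
\I^{-1}D\I=\la\pa_\la+O_y(\la)\nabla_y+O_y(\la^2)\nabla_H+O_y(\la^2).
\end{gathered}
\end{equation}
By \eqref{phi}, $V-1$ and $(\la\pa_\la+X)V$ are $O(r_0^2)$ on $M$. In particular $V\ge3/4$.

We will use the Lipschitz weight
\[
\eta=\min(\la e^{r/4\la},r_0).
\]
It satisfies $\eta\ge\la$, $\la|\nabla\eta|\le\eta/4$ and $|(\la\pa_\la+X)\eta|\le2\eta$, and it equals $r_0$ where $\zeta\neq1$. Every $O_y(\la^2)$ is bounded by $C\eta^2$.

\begin{lem}[\textbf{Commutators}]\label{l:comm}
Let $\Pi=g-\nabla X$. For real $f$,
\[
\mathfrak q_\pm(f):=\ip{[D,L_\pm]f}f=2\la^2\int\Pi(\nabla f,\nabla f)+\int q_\pm f^2,
\]
where $|q_\pm|\le C\eta^2$ and $\Pi(\nabla f,\nabla f)\ge\frac12\mathbf 1_\Omega|\nabla_Hf|^2-C\eta^2|\nabla f|^2$.
\end{lem}

\begin{proof}
Integration by parts gives the formula with
\[
q_-=\tfrac12\la^2\Delta\dv X+(\la\pa_\la+X)(V-P),
\]
and with $pP$ in place of $P$ for $q_+$. By \eqref{DR},
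\[
(\la\pa_\la+X)P=\tfrac2k(k-\dv X)P+O(\la^\infty).
\]
So $q_\pm=O_y(\la^2)$ on $\Omega$ by \eqref{core}, and $q_\pm=O(r_0^2)$ elsewhere. The bound on $\Pi$ follows from \eqref{hess} on $\Omega$ and from \eqref{phi} elsewhere.
\end{proof}

Let $Z=\I\big(\zeta(\Lambda Q+\la a_1\cdot\nabla\Lambda Q)\big)$. To first order in $\la$, the functions $R$ and $Z$ are the translates of $Q$ and $\Lambda Q$ by the same vector. So \eqref{alg}, \eqref{lead} and \eqref{core} give
\begin{equation}\label{Z}
L_+Z=-2R+O(\la^2),\qquad DZ=O(\la),\qquad(Z,R)=O(\la^2),
\end{equation}
uniformly on $\Sigma$, the first two in $L^2$ of the fibers.

\begin{lem}\label{l:prod}
Let $Y\in\{R,Z\}$, and let $\chi\in H^1(\Sigma)$ and $f\in H^1(M)$ be real. Then $\|(f,Y)\|_{H^1(\Sigma)}\lesssim\|f\|+\|\nabla_Hf\|_{L^2(\Omega)}$, and
\[
\big|\ip{L_\pm(\chi Y)}f-\ip{\chi L_\pm Y}f\big|\lesssim\la^2\|\nabla\chi\|_{L^2(\Sigma)}\big(\|(f,Y)\|_{H^1(\Sigma)}+\|f\|_1\big).
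\]
\end{lem}

\begin{proof}
The functions $Y$, $|y|Y$, $\nabla_HY$ and $r\nabla Y$ are bounded in $L^2$ of each fiber. Hence $\nabla(f,Y)=(\nabla_Hf,Y)+O(\|f\|)$ in $L^2(\Sigma)$, which gives the first bound. The difference to be estimated equals
\begin{equation}\label{prod}
\la^2\int\nabla\chi\cdot(Y\nabla f-f\nabla Y).
\end{equation}
By \eqref{fermi}, $\nabla\chi\cdot\nabla f=\nabla_\Sigma\chi\cdot\nabla_Hf+O(r)|\nabla\chi||\nabla f|$, and likewise for $Y$. So \eqref{prod} is $\la^2\int_\Sigma\nabla\chi\cdot\nabla(f,Y)+O(\la^2\|\nabla\chi\|_{L^2}\|f\|_1)$.
\end{proof}

\begin{lem}[\textbf{Coercivity}]\label{l:coer}
For real $f$ write $f=\alpha R+h$ with $\alpha=(f,R)/(R,R)$. If $\ip fR=0$, then
\[
\ip{L_-f}f\gtrsim\|h\|_1^2+\la^2\|\alpha\|_{H^1(\Sigma)}^2 .
\]
For every real $f$, $\|L_-f\|_{-1}^2\lesssim\ip{L_-f}f+O(\la^\infty)\|f\|^2$.
\end{lem}

\begin{proof}
By \eqref{prod} and \eqref{DR},
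\[
\ip{L_-(\alpha R)}{\alpha R}=\la^2\|R\nabla\alpha\|^2+O(\la^\infty)\|f\|^2.
\]
Since $(h,R)=0$, Lemma \ref{l:prod} gives
\[
\ip{L_-(\alpha R)}h=O(\la^2\|\nabla\alpha\|_{L^2}\|h\|_1)+O(\la^\infty)\|f\|^2.
\]
To treat $h$, localize with a partition $\zeta_1^2+\zeta_2^2=1$ at the scale $|y|\sim\log^2\la$, with $\zeta_1$ supported in $\Omega$. The localization error is $o(\|h\|^2)$. On the support of $\zeta_2$ we have $V-P\ge1/2$. On $\Omega$, the form of $L_-$ is that of $L_-^0-\la^2\Delta_H$ up to $o(\|\cdot\|_1^2)$, and $(\I^{-1}\zeta_1h,Q)=o(\|h\|)$ in $L^2(\Sigma)$. Hence $\ip{L_-h}h\gtrsim\|h\|_1^2$. Altogether, for every $f$,
\[
\ip{L_-f}f+O(\la^\infty)\|f\|^2\gtrsim\|h\|_1^2+\la^2\|\nabla\alpha\|_{L^2}^2 .
\]
If $\ip fR=\int_\Sigma\alpha\,(R,R)=0$, the Poincar\'e inequality gives the first claim. The second is the Cauchy--Schwarz inequality for the nonnegative form $L_-+O(\la^\infty)$.
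\end{proof}

\section{Carleman estimate}\label{s:carl}

\begin{pro}\label{p:carl}
For every large $s$ there exist $t_s>0$ and $C$ such that
\[
\|t^sv\|_{L^2_tH^1}\le C\|t^{s-5}\cP v\|_{L^2_tH^1}\qquad\text{for all }v\in C_c^\infty((0,t_s)\times M).
\]
\end{pro}

Let $A=2s-5$. For a function $\phi$ compactly supported in $(0,\la_0)$ we set
\[
\av\phi=\int_0^{\la_0}\phi(\la)\la^{A-1}d\la,\qquad\text{so that}\quad\av{\la\pa_\la\phi}=-A\av\phi .
\]
We will choose $r_0$ small, $A$ large, and last $\la_0$ small. Until the final step, the constants in $\lesssim$ are independent of these three parameters.

We first remove the phase invariance. Consider smooth real $f_1,f_2$, compactly supported in $\la\in(0,\la_0)$, and a function $\nu(\la)$ such that
\begin{equation}\label{sys}
\begin{gathered}
\mu Df_1=L_-f_2+G_1,\qquad\mu Df_2=-L_+f_1+\nu R+G_2,\\
\ip{f_1}R=\ip{f_2}R=0 .
\end{gathered}
\end{equation}
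Set $G=G_1+iG_2$, $\ba=\ip{L_+f_1}{f_1}$ and $\bb=\ip{L_-f_2}{f_2}$. Note that $\bb\ge0$, while $\ba$ has no sign. Define
\[
\la^2\cN^2=\bb+\|\eta f_1\|_1^2+\la^2\|\nabla_Hf_1\|_{L^2(\Omega)}^2+\la^{-6}\|G\|_1^2,\qquad\bN=\av{\la^2\cN^2}.
\]
We are going to prove that
\begin{equation}\label{goal}
\bN\lesssim\av{\la^{-6}\|G\|_1^2}.
\end{equation}
We write $o(\bN)$ for a quantity bounded by $\varepsilon\bN$, where $\varepsilon$ depends only on $(r_0,A,\la_0)$ and tends to $0$ with $\la_0$.

Decompose $f_2=\alpha R+h$ as in Lemma \ref{l:coer}. At each time,
\begin{equation}\label{basic}
\|f_1\|_1+\|f_2\|_1+\|\alpha\|_{H^1}\lesssim\cN,\qquad\|h\|_1+\|\eta f_2\|+\|L_-f_2\|_{-1}\lesssim\bb^{1/2}\le\la\cN .
\end{equation}
Pairing the second equation with $R$ gives $|\nu|\lesssim\|f_1\|+\la^4\cN$.

\medskip

\textbf{Estimate induced by the energy.} The terms $\ip{L_+f_1}{L_-f_2}$ cancel in the derivative of $\ba+\bb$. So by \eqref{DR},
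\[
\la\pa_\la(\ba+\bb)=\mathfrak q_+(f_1)+\mathfrak q_-(f_2)+O(\la^3\cN^2).
\]
Lemma \ref{l:comm} gives $\mathfrak q_+(f_1)\ge\la^2\|\nabla_Hf_1\|^2_{L^2(\Omega)}-C\|\eta f_1\|_1^2$. For $f_2$ we use that $[D,L_-]R=O(\la^\infty)$. With $\xi=R\nabla\alpha+\nabla h$, expanding both sides shows that
\begin{multline*}
\mathfrak q_-(f_2)-\ip{[D,L_-]R}{\alpha^2R+2\alpha h}\\
=2\la^2\int\Pi(\xi,\xi)+\int q_-h^2-4\la^2\int h\,\Pi(\nabla R,\nabla\alpha).
\end{multline*}
The first two terms on the right are at least $-Cr_0^2\bb$, by Lemmas \ref{l:comm} and \ref{l:coer}. By \eqref{hess}, the last one is $O(\la^2\|h\|\|\nabla\alpha\|_{L^2})=O(\la\bb)$. Therefore
\begin{equation}\label{energy}
A\av{\ba+\bb}+\av{\la^2\|\nabla_Hf_1\|_{L^2(\Omega)}^2}\le C\av{\|\eta f_1\|_1^2+r_0^2\bb}+o(\bN).
\end{equation}

\textbf{Estimate away from $\Sigma$.} By \eqref{sys}, \eqref{basic} and the properties of $\eta$,
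\[
\mu\la\pa_\la\ip{\eta^2f_1}{f_2}=\ip{L_-f_2}{\eta^2f_2}-\ip{L_+f_1}{\eta^2f_1}+\nu\ip R{\eta^2f_1}+O(\la^3\cN^2).
\]
Since $\ip{\eta^2f_1}{f_2}=O(\la^2\cN^2)$, the left hand side contributes $o(\bN)$ after integration. We have $\|\eta^2f_2\|_1\lesssim(\la+r_0^2)\bb^{1/2}$ and $\|\eta^2R\|\lesssim\la^2$. Finally, since $P\eta^2\lesssim\la^2$,
\begin{align*}
\ip{L_+f_1}{\eta^2f_1}&=\la^2\|\nabla(\eta f_1)\|^2+\int\big((V-pP)\eta^2-\la^2|\nabla\eta|^2\big)f_1^2\\
&\ge\tfrac12\|\eta f_1\|_1^2-C\la^2\|f_1\|^2 .
\end{align*}
With $\la^2\|f_1\|^2\lesssim\|\eta f_1\|_1\,\la\|f_1\|_{-1}$, we obtain
\begin{equation}\label{agmon}
\av{\|\eta f_1\|_1^2}\le C\av{\la^2\|f_1\|_{-1}^2+r_0^2\bb}+o(\bN).
\end{equation}

\textbf{Estimate for the mass of the fibers.} Let $\delta=(f_1,R)$. We claim that
\begin{equation}\label{delta}
\av{\|\delta\|_{H^{-1}(\Sigma)}^2}+\av{\la^2\|\delta\|^2_{L^2(\Sigma)}}=o(\bN).
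\end{equation}
Put $\chi=(1-\Delta_\Sigma)^{-1}\delta$. For a fixed $\psi\in H^1(\Sigma)$,
\[
\la\pa_\la\int_\Sigma\delta\psi=\mu^{-1}\ip{L_-f_2+G_1}{\psi R}+\ip{f_1}{D(\psi R)}=O(\la\cN\|\psi\|_{H^1}),
\]
by Lemma \ref{l:prod}, \eqref{DR}, \eqref{core} and $(f_2,R)=\alpha\,(R,R)$. Thus $\|\la\pa_\la\chi\|_{H^1}\lesssim\la\cN$. Next,
\[
\mu\la\pa_\la\ip{f_2}{\chi Z}=-\ip{L_+(\chi Z)}{f_1}+\ip{\nu R+G_2}{\chi Z}+\mu\ip{f_2}{D(\chi Z)} .
\]
By \eqref{Z} and Lemma \ref{l:prod}, the first two terms on the right add up to
\[
2\|\chi\|_{H^1}^2+O(\la^2\cN\|\chi\|_{H^1}).
\]
By \eqref{Z} again, $(f_2,Z)=\alpha\,(R,Z)+(h,Z)$ is $O(\la\cN)$ in $L^2(\Sigma)$. So the third term is $O(\la^3\cN^2+\la^2\cN\|\chi\|_{H^1})$, and $\ip{f_2}{\chi Z}=O(\la\cN\|\chi\|_{L^2})$. Integrating,
\[
\av{\|\chi\|_{H^1}^2}\lesssim A\av{\la^2\cN\|\chi\|_{H^1}}+\av{\la^3\cN^2}.
\]
This bounds the first term of \eqref{delta}. The second follows by interpolation, since $\|\delta\|_{H^1}\lesssim\cN$.

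\medskip

\textbf{Hardy inequality in time.} Let $K$ be the inverse of $L_-^0$ on $Q^\perp$, extended by $KQ=0$. It is symmetric, nonnegative, $O(k)$-invariant and bounded from $L^2(\R^k)$ to $H^2(\R^k)$. We let it act on each fiber and set
\[
\tilde f=\zeta\I^{-1}f_1,\qquad w=\I(\zeta K\tilde f),\qquad e=f_1-L_-w,
\]
\[
\mathbf n=\ip w{f_1}=\ip{K\tilde f}{\tilde f},\qquad\mathbf d=\ip{L_-f_2}w .
\]
As $K$ commutes with $\nabla_H$, we have $\|w\|_1+\|\nabla_Hw\|\lesssim\cN$. In particular $|\mathbf d|\lesssim\la\cN^2$.

Up to errors $o(\cN)$ in the norm $\|\cdot\|_{-1}$, we may replace $L_-w$ by $\I L_-^0(\zeta K\tilde f)$, and then by
\[
\I\zeta L_-^0K\tilde f=\zeta^2f_1-\|Q\|_{L^2}^{-2}(\tilde f,Q)\,\I(\zeta Q).
\]
Moreover $(\tilde f,Q)=\delta+o(\cN)$ in $L^2(\Sigma)$, and $\|(1-\zeta^2)f_1\|\le r_0^{-1}\|\eta f_1\|=o(\cN)$. By \eqref{delta},
\begin{equation}\label{e}
\av{\la^2\|e\|_{-1}^2}=o(\bN),\qquad\text{hence}\quad\av{\la^2\ip{L_-w}w}=\av{\la^2\mathbf n}+o(\bN).
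\end{equation}

By \eqref{core} and $\la\pa_\la\zeta=o(1)$ at fixed $y$,
\[
\la\pa_\la\mathbf n=2\ip w{Df_1}+o(\cN^2)=2\mathbf d/\mu+o(\cN^2).
\]
Multiply by $\la^2$ and integrate. With $\theta=(A+2)/2$, this gives
\begin{equation}\label{dn}
\av{\la\mathbf d}=-\theta\av{\la^2\mathbf n}+o(\bN).
\end{equation}
We now apply the inequality $L_-\ge-O(\la^\infty)$ to $f_2+\theta\la w$. By \eqref{e} and \eqref{dn},
\begin{equation}\label{hardy}
\theta^2\av{\la^2\mathbf n}\le\av\bb+o(\bN).
\end{equation}
Since $f_1=L_-w+e$, Lemma \ref{l:coer} then yields
\begin{equation}\label{low}
\av{\la^2\|f_1\|_{-1}^2}\le CA^{-2}\av\bb+o(\bN).
\end{equation}

\textbf{Virial estimate.} Let $\mathbf c=\ip{f_1}{f_2}$. Then
\[
\mathbf c-\mathbf d=\ip eh+\int_\Sigma\delta\alpha-\ip{L_-(\alpha R)}w .
\]
The last term is $O(\la^2\cN^2)$ by Lemma \ref{l:prod}. So \eqref{basic}, \eqref{delta} and \eqref{e} give $\av{\la|\mathbf c-\mathbf d|}=o(\bN)$. On the other hand, \eqref{sys} gives
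\[
\mu\la\pa_\la\mathbf c=\bb-\ba+O(\la^4\cN^2).
\]
Using $\mu=\la+O(\la^2)$, \eqref{dn} and \eqref{hardy},
\[
\av{\bb-\ba}=-(A+1)\av{\la\mathbf d}+o(\bN)\le\frac{2(A+1)}{A+2}\av\bb+o(\bN).
\]
The constant on the right is strictly less than $2$, and this is the decisive point. For $A\ge2$ we get
\begin{equation}\label{pos}
A\av{\ba+\bb}\ge\frac{2A}{A+2}\av\bb-o(\bN)\ge\av\bb-o(\bN).
\end{equation}

Combining \eqref{pos}, \eqref{energy}, \eqref{agmon} and \eqref{low},
\[
\av{\bb+\|\eta f_1\|_1^2+\la^2\|\nabla_Hf_1\|_{L^2(\Omega)}^2}\le C(A^{-2}+r_0^2)\av\bb+o(\bN).
\]
We fix $r_0$ small once and for all. For every large $A$, and $\la_0$ small depending on $A$, this proves \eqref{goal}.

\begin{proof}[Proof of Proposition \ref{p:carl}]
Constants may now depend on $A$. Let $f=f_1+if_2=e^{-i\Theta}v$, which solves \eqref{sys0}, and let $z_j=\ip{f_j}R/\|R\|^2$. By \eqref{DR},
\[
|\mu\la z_1'|\lesssim\|G\|+O(\la^\infty)\|f\| .
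\]
The functions $f_j-z_jR$ solve \eqref{sys} with $\nu=-\mu\la z_2'$ and with a source $\tilde G$ such that
\[
\|\tilde G\|_1\lesssim\|G\|_1+|z_1|+O(\la^\infty)\|f\|.
\]
Let $\bN$ be the quantity attached to these functions. Hardy's inequality $\av{\la^jz^2}\lesssim\av{\la^j(\la z')^2}$, valid for $A+j>0$, gives
\[
\av{\la^{-6}z_1^2}\lesssim\av{\la^{-8}\|G\|^2+O(\la^\infty)\|f\|^2},\qquad\av{\la^4z_2^2}\lesssim\av{\la^2\nu^2}\lesssim\bN .
\]
With \eqref{goal}, we conclude that $\av{\la^4\|f\|_1^2}\lesssim\av{\la^{-8}\|G\|_1^2}$ for small $\la_0$. Since $\la\nabla\Theta$ is bounded, multiplication by $e^{\pm i\Theta}$ is bounded for $\|\cdot\|_1$. Finally $\la\|v\|_{H^1}\le\|v\|_1\le\|v\|_{H^1}$ and $\la\sim t$. Hence
\[
\int t^{A+5}\|v\|_{H^1}^2dt\lesssim\int t^{A-5}\|\cP v\|_{H^1}^2dt. \qedhere
\]
\end{proof}

\section{Conclusion}\label{s:concl}

\begin{pro}[\textbf{Right inverse}]\label{p:inv}
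For each integer $m\ge0$ there is $C_m$ with the following property. For every large $s$ and every $t_0\le t_s$, there is a real linear operator $\mathcal R$ such that $\cP\mathcal RF=F$ on $(0,t_0)\times M$, $\mathcal RF\in C((0,t_0),H^m)$ and
\[
\sup_{t<t_0}t^{C_m-s}\|\mathcal RF(t)\|_{H^m}\le C\sup_{t<t_0}t^{-s}\|F(t)\|_{H^m},
\]
whenever the right hand side is finite. The constant $C$ does not depend on $t_0$.
\end{pro}

\begin{proof}
Let $Y^j_s$ be the space of $v$ with $t^{-s}v\in L^2((0,t_0),H^j)$. The operator $\cP$ is symmetric for the real $L^2$ product in space and time. By Proposition \ref{p:carl}, for $F\in Y_s^{-1}$ the map
\[
\cP\phi\mapsto\int\ip F\phi\,dt,\qquad\phi\in C_c^\infty((0,t_0)\times M),
\]
is well defined and bounded on a real subspace of $Y^1_{5-s}$. Extend it by continuity, and by zero on the orthogonal complement. We obtain $v=\mathcal RF\in Y^{-1}_{s-5}$, depending linearly and boundedly on $F$, with $\cP v=F$.

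It remains to gain regularity. Below, the exponents $C$ do not depend on $s$. Each derivative of $V_1$ and $V_2$ is $O(t^{-C})$. Since $V_1$ is real, the propagator of $i\pa_t+\Delta+V_1$ between two times $t,t'$ is unitary on $L^2$. Its norm on $H^j$ is $O(\min(t,t')^{-C})$. This follows by induction for $j\ge1$, since $[(1-\Delta)^{j/2},V_1]$ has order $j-1$, and by duality for $j=-1$.

Suppose that $v\in Y^j_{s-C}$ with $-1\le j<m$. We remove the term $V_2\bar v$ by the normal form
\[
z=v-\tfrac12(1-\Delta)^{-1}(V_2\bar v).
\]
The conjugate equation gives $i\pa_t\bar v-\Delta\bar v\in Y^j_{s-C}$. Hence
\[
(i\pa_t+\Delta)(V_2\bar v)-2\Delta(V_2\bar v)\in Y^{j-1}_{s-C},
\]
and therefore $(i\pa_t+\Delta+V_1)z\in Y^{j+1}_{s-C}$. Write Duhamel's formula for $z$ from a time $t'$, and let $t'\to0$ along a sequence on which $\|z(t')\|_{H^j}=O(t'^{\,s-C})$. For large $s$ the boundary term tends to $0$. So $z$, and then $v$, belong to $Y^{j+1}_{s-C}$.

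After $m+1$ steps, $v$ and $(i\pa_t+\Delta)v$ belong to $Y^m_{s-C}$, with the corresponding bounds. Duhamel's formula for $e^{it\Delta}$ from $t=0$ completes the proof.
\end{proof}

\textbf{Proof of Theorem \ref{t:ex}.} The function $U+v$ solves \eqref{nls} if
\[
v=-\mathcal R(F_0+\mathcal Q(v)),
\]
where $F_0=O(t^\infty)$ is the error in \eqref{err}, and $\mathcal Q(v)$ is a polynomial in $U,\bar U,v,\bar v$ which is at least quadratic in $(v,\bar v)$. As $H^m$ is an algebra, on its unit ball
\[
\|\mathcal Q(v)-\mathcal Q(v')\|_{H^m}\lesssim t^{-C'}(\|v\|_{H^m}+\|v'\|_{H^m})\|v-v'\|_{H^m},
\]
with $C'$ independent of $s$. Take $s$ large, with $s\ge2C_m+C'+1$. For small $t_0$, the map $v\mapsto-\mathcal R(F_0+\mathcal Q(v))$ is then a contraction of the set
\[
\{v\in C((0,t_0),H^m):\ \|v(t)\|_{H^m}\le t^{s-C_m}\}.
\]
This gives a solution with $\|u(t)-U(t)\|_{H^m}\le t$. Now $U$ is supported in $\{r\le2\la\log^2\la\}$. By \eqref{lead} and $\la=t+O(t^2)$,
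\[
\|U-e^{i\Gamma}t^{-k/2}Q(r/t)\|_1=O(t).
\]
Properties 1), 2) and 3) follow for the solution $\bar u(T-t)$ with $T=t_0/2$. \qed

\medskip

\textbf{Proof of Theorem \ref{t:nec}.} Set
\[
\rho=|u|^2,\qquad\mathsf j=\im(\bar u\nabla u),\qquad S=\re(\nabla u\otimes\nabla\bar u)\ge0,\qquad\varpi=\tfrac{p-1}{2(p+1)}|u|^{p+1}.
\]
The conservation of mass, momentum and energy reads
\begin{equation}\label{cons}
\begin{gathered}
\pa_t\rho=-2\dv\mathsf j,\qquad\pa_t\mathsf j=-2\dv(S-\varpi g)+\tfrac12\nabla\Delta\rho,\\
\int(\tr S-k\varpi)=2E .
\end{gathered}
\end{equation}
Let $\chi_l(t)\ge0$ be uniformly bounded weights such that $Z_l=\int\chi_l\|\nabla u\|^2dt$ is finite and tends to infinity. Along a subsequence, $Z_l^{-1}\int\chi_lS\,dt$ and $Z_l^{-1}\int\chi_l\varpi\,dt$ converge weakly to nonnegative measures $\bar S$ and $\bar\varpi$. These are supported in $\mathcal S(u)$, and
\begin{equation}\label{trace}
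\tr\bar S(M)=k\,\bar\varpi(M)=1 .
\end{equation}

a) Take $\chi_l=(t_l-t)_+$ with $t_l\uparrow T$. Then $Z_l\to\infty$ because \eqref{merle} fails. For smooth $\phi$, the quantity $\int\phi\rho$ is bounded. By Taylor's formula, so is $\int_0^T\chi_l\frac{d^2}{dt^2}\big(\int\phi\rho\big)dt$. Hence \eqref{cons} gives
\[
\int\nabla^2\phi:d\bar S=\int\Delta\phi\,d\bar\varpi .
\]
First choose $\phi=r^2/2$ near $\Sigma$. We find that the normal trace of $\bar S$ has total mass $1$. By \eqref{trace} and positivity, only the normal block of $\bar S$ is nonzero. Next choose $\phi=\alpha(\sigma)+a(\sigma)\cdot x$ near $\Sigma$. The normal block of its Hessian vanishes on $\Sigma$, so
\[
\int_\Sigma(\Delta_\Sigma\alpha-\mathbf H\cdot a)\,d\bar\varpi=0\qquad\text{for all }\alpha,a .
\]
Thus $\bar\varpi$ is harmonic on $\Sigma$, hence a positive multiple of $d\sigma$. It follows that $\mathcal S(u)=\Sigma$ and $\mathbf H=0$.

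\smallskip

b) We use the following result of Arroyo-Rabasa, De Philippis, Hirsch and Rindler. It is \cite[Theorem 1.3]{ADHR} for the operator $(\mathfrak m,\mathfrak m')\mapsto\dv\mathfrak m-\mathfrak m'$. \emph{If the row divergence of a matrix valued measure $\mathfrak m$ on an open subset of $\R^n$ is a measure, then $d\mathfrak m/d|\mathfrak m|$ has rank less than $d$ at $|\mathfrak m|$-almost every point of any $\mathcal H^d$-null Borel set.}

Let $\psi\in C_c^\infty(0,\infty)$ be equal to $1$ on $[\frac12,1]$, and take $\chi_l=\psi^2((T-t)/\tau_l)$. By assumption we may choose $\tau_l\to0$ with $\tau_lZ_l\gtrsim1$. For every vector field $Y$, the Cauchy--Schwarz inequality and the conservation of mass give
\[
\Big|\frac1{Z_l}\iint\chi_l'\,\mathsf j\cdot Y\Big|^2\lesssim\frac1{\tau_lZ_l}\cdot\frac1{Z_l}\iint\chi_lS(Y,Y).
\]
So along a subsequence $Z_l^{-1}\int\chi_l'\,\mathsf j\,dt$ converges to a measure $\bar{\mathsf j}$ such that
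\begin{equation}\label{cs}
\Big|\int Y\cdot d\bar{\mathsf j}\Big|^2\lesssim\int d\bar S(Y,Y).
\end{equation}
This inequality extends to bounded Borel fields. The measures $Z_l^{-1}\int\chi_l''\rho\,dt$ are bounded too. By \eqref{cons}, $2\dv(\bar S-\bar\varpi g)=\bar{\mathsf j}$, and $\dv\bar{\mathsf j}$ is a measure.

Let $S_*,\varpi_*,\mathsf j_*$ be the densities of $\bar S,\bar\varpi,\bar{\mathsf j}$ with respect to $\bar\varpi+\tr\bar S$. By \eqref{cs}, $\mathsf j_*$ exists and is orthogonal to $\ker S_*$. In local charts, apply the quoted result with $d=n-k+1$ to the matrix formed by the rows of $\bar S-\bar\varpi g$ and the additional row $\bar{\mathsf j}$. At almost every point, the space
\[
N=\{\xi:\ S_*\xi=\varpi_*\xi,\ \mathsf j_*\cdot\xi=0\}
\]
has dimension at least $k$. Hence $\tr S_*\ge k\varpi_*$, and \eqref{trace} forces equality almost everywhere. It follows that $\varpi_*>0$, that $\dim N=k$, and that $S_*$ is $\varpi_*$ times the orthogonal projection on $N$. Then $\mathsf j_*\in N\cap N^\perp$, so $\bar{\mathsf j}=0$. We conclude that
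\[
\int\dv_{N^\perp}Y\,d\bar\varpi=0\qquad\text{for every smooth vector field }Y.
\]
This means that the varifold with weight $\bar\varpi$ and planes $N^\perp$ is stationary. \qed

\end{document}
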